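\documentclass[aps,onecolumn,letterpaper]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ce}{c_{\rm entr}}
\newcommand{\cs}{c_\star}

\begin{document}

\begin{center}{\Large\textbf{The Sharp Threshold for Stable Algorithms in the Symmetric Binary Perceptron\\ at Small Density, and the Limits of Local Entropy}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We ask which geometric transition marks the onset of algorithmic hardness in the symmetric binary perceptron. We work at small constraint density $\alpha$ and margin $\kappa=c\sqrt{\alpha/\log(1/\alpha)}$. i) We determine the threshold for stable algorithms to leading order. It lies at $c=\cs$, the value of a one-dimensional control problem for Brownian motion. Above $\cs$ a stable algorithm finds a solution in linear time, and below $\cs$ every stable algorithm fails with high probability. ii) We prove that $1.63<\cs\le\pi/\sqrt2$. iii) We prove, with no concentration hypothesis, that there are solutions with monotone local entropy as soon as $c>\ce\approx1.429$, as predicted by Barbier, El Alaoui, Krzakala and Zdeborov\'a. For $\ce<c<\cs$, stable algorithms therefore fail although the local entropy is monotone and the multi overlap-gap property is absent. Neither criterion gives the threshold for this class.
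\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Motivation}

Let $G$ be an $M\times N$ matrix with i.i.d.\ standard Gaussian entries, where $M=\lfloor\alpha N\rfloor$. The symmetric binary perceptron (SBP) \cite{APZ} asks for a point of
\[
S(G,\kappa)=\big\{x\in\{-1,+1\}^N:\ \|Gx\|_\infty\le\kappa\sqrt N\big\}.
\]
For small $\alpha$ this set is nonempty down to margins of order $2^{-1/\alpha}$, and almost all of its points are isolated \cite{APZ,PX,ALS1}. Efficient algorithms need much larger margins. The online algorithm of Bansal and Spencer \cite{BS} works for $\kappa\ge C\sqrt\alpha$ (see \cite{Wen} for Gaussian entries), and this order is optimal among online algorithms \cite{GKPX2}. Gamarnik, K{\i}z{\i}lda\u{g}, Perkins and Xu \cite{GKPX} ruled out stable algorithms below a constant multiple of $\sqrt{\alpha/\log(1/\alpha)}$.

Two criteria have been proposed for the exact location of the threshold. The first comes from the work of Baldassi et al.\ \cite{Bal1,Bal2}. It predicts that the problem is easy precisely when some solution has a monotone \emph{local entropy}, meaning that the number of solutions at a given distance from it grows with the distance. The second \cite{GKPX} places the threshold at the onset of the \emph{$m$-overlap-gap property} ($m$-OGP) as $m\to\infty$. This property is the absence of $m$ solutions whose pairwise overlaps all lie in some interval.

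Barbier, El Alaoui, Krzakala and Zdeborov\'a \cite{BEKZ} evaluated the first criterion at small $\alpha$. They found that the local entropy around high-margin solutions becomes monotone at $\kappa\approx1.429\sqrt{\alpha/\log(1/\alpha)}$. Their theorem assumes a concentration property, and the constant comes from a heuristic rescaling. They asked whether algorithms reach this value, or whether local entropy fails to indicate hardness. We answer this question for stable algorithms.

\subsection{Summary of our results}

\paragraph{The threshold:} Write $\kappa=c\sqrt{\alpha/\log(1/\alpha)}$. Steer a Brownian motion over a long time, using an adapted drift whose mean square is at most $1/2$ at every instant. Let $\cs$ be the half-width of the narrowest interval in which it can be made to end. We show that, as $\alpha\to0$, stable algorithms succeed for $c>\cs$ and fail for $c<\cs$. The algorithm that attains the threshold runs in time linear in the size of $G$. The class it matches contains Lipschitz algorithms and polynomials of bounded degree.

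\paragraph{The two criteria miss the threshold:} We prove that solutions with monotone local entropy exist for $c>\ce\approx1.429$, and that the $m$-OGP is then absent for every $m$. We also prove that $\cs>1.63$. So local entropy predicts the correct scale but not the correct threshold. At a given small margin, it overestimates the largest density that stable algorithms can handle by a factor of at least $1.3$.

\paragraph{Relation to earlier work:} A control problem of the same form, with a different bound on the drift, was found by Fiedler, Jackson, Lacker and Niles-Weed \cite{FJLN} as the limit of \emph{online} vector balancing. The closest work on offline algorithms is that of Huang, Sellke and Sun \cite{HSS}. At fixed $\alpha$ they characterize the margin distributions reachable by Lipschitz algorithms, through a different control problem. They also announce a companion paper on asymptotics for the SBP, which we have not seen.

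Our proofs do not use the results of \cite{FJLN,HSS}, but they borrow several ideas. Trees of solutions come from the branching OGP of Huang and Sellke \cite{HS1}, and reading such a tree as a martingale with a budget comes from \cite{HSS}. The uniform concentration argument in Lemma~\ref{lem:level} is due to Subag \cite{Sub} and Huang and Sellke \cite{HS2}. Ramsey theory was used for the SBP in \cite{GKPX}. Corrections in shrinking rounds go back to \cite{KR,ALS2}.

\subsection{Organization of the paper and the level of rigour}

Section~\ref{sec:main} states the theorems. Section~\ref{sec:local} treats the local entropy, and Section~\ref{sec:control} bounds $\cs$. Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:hard} proves the matching barrier. All theorems are unconditional. The barrier concerns stable algorithms and says nothing about arbitrary polynomial-time algorithms. We characterize $\cs$ and bound it, but we have no closed form for it.

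\section{Definitions and main theorems}\label{sec:main}

Throughout, $\alpha$ is small and fixed while $N\to\infty$, and ``w.h.p.'' refers to this limit. Put
\[
L=\log(1/\alpha),\qquad \lambda=\sqrt{L/(\alpha N)} .
\]
Then $x\in S(G,c\sqrt{\alpha/L})$ if and only if $\|\lambda Gx\|_\infty\le c$. On $\R^M$ we use the normalized product $\langle Y,Y'\rangle_M=\langle Y,Y'\rangle/M$ and its norm $\|\cdot\|_M$. We write $d_c(Y)$ for the distance in this norm from $Y$ to the cube $[-c,c]^M$.

\emph{Stable algorithms.} An algorithm is a sequence of maps $A(G,\omega)\in\{-1,+1\}^N$, where the seed $\omega$ is independent of $G$. Let $G_\eta$ be a copy of $G$ with entrywise correlation $1-\eta$, and let $d_H$ be the Hamming distance. We call $A$ \emph{stable} if for every $\delta>0$,
\begin{equation}\label{eq:stable}
\lim_{\eta\to0}\ \frac1\eta\,\limsup_{N\to\infty}\ \P\Big(d_H\big(A(G,\omega),A(G_\eta,\omega)\big)>\delta N\Big)=0 .
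\end{equation}
For example, let $A_i=\mathrm{sign}(f_i(G)-U_i)$ with $U_i$ i.i.d.\ uniform on $[-1,1]$. Suppose that $f$ is a polynomial of bounded degree with $\E\|f\|^2=O(N)$, or that $f$ is $O(1)$-Lipschitz in the Frobenius norm. Hypercontractivity in the first case, and Gaussian concentration in the second, give $\E\|f(G)-f(G_\eta)\|^4=O(\eta^2N^2)$ for large $N$. Markov's inequality then gives \eqref{eq:stable}.

\emph{The control problem.} Let $W$ be a standard Brownian motion on a filtered probability space. A progressively measurable drift $b$ is \emph{admissible} if $\E b_t^2\le1/2$ for all $t$. Define
\begin{equation}\label{eq:control}
\Delta_T(c)=\inf\Big\|\Big(\Big|W_T+\int_0^Tb_t\,dt\Big|-c\Big)_+\Big\|_{L^2},\qquad
\Delta(c)=\sup_{T>0}\Delta_T(c),\qquad \cs=\inf\{c:\Delta(c)=0\},
\end{equation}
where the first infimum runs over all such spaces and admissible drifts. The function $\Delta$ is nonincreasing and $1$-Lipschitz.

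\begin{theorem}\label{thm:main}
Fix $c\ge0$ and $\varepsilon>0$. The following hold for all sufficiently small $\alpha$.
\begin{enumerate}
\item[(a)] If $c>\cs$, a stable algorithm using $O(MN)$ arithmetic operations outputs a point of $S(G,c\sqrt{\alpha/L})$ w.h.p.
\item[(b)] If $c<\cs$, every stable algorithm outputs a point of $S(G,c\sqrt{\alpha/L})$ with probability tending to zero.
\item[(c)] For any $c$, a stable algorithm using $O(MN)$ operations outputs $x$ with $d_c(\lambda Gx)\le\Delta(c)+\varepsilon$ w.h.p. The output of every stable algorithm satisfies $d_c(\lambda Gx)\ge\Delta(c)-\varepsilon$ w.h.p.
\end{enumerate}
\end{theorem}

\emph{Local entropy.} Let $Z(x_0,\kappa,r)$ be the number of $y\in S(G,\kappa)$ with $d_H(x_0,y)=rN$. Let $\hh(s)$ be the entropy of a $\pm1$-valued random variable of variance $s$. With $Z\sim N(0,1)$, of density $\varphi$, set
\[
P_\kappa(s)=\P(\sqrt s\,|Z|\le\kappa),\qquad \psi_\kappa(s)=\hh(s)+\alpha\log P_\kappa(s),\qquad
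\ce^2=4\sup_{z>0}\frac{z^3\varphi(z)}{\P(|Z|\le z)} .
\]
The constant $\ce\approx1.429$ is the entropic threshold of \cite{BEKZ}.

\begin{theorem}\label{thm:bounds}
We have $\ce<1.54$ and $1.63<\cs\le\pi/\sqrt2$. Moreover $\Delta(0)=1/\sqrt2$.
\end{theorem}

\begin{theorem}\label{thm:local}
Let $c>\ce$, let $\alpha$ be small enough, and put $\kappa=c\sqrt{\alpha/L}$ and $\kappa_0=e^{-1/(4\alpha)}$. Then $\psi_\kappa'\ge1/4$ on $(0,1]$. W.h.p.\ there is $x_0\in S(G,2\kappa_0)$ such that
\begin{equation}\label{eq:local}
\Big|\frac1N\log Z(x_0,\kappa,r)-\psi_\kappa\big(4r(1-r)\big)\Big|\le e^{-1/(5\alpha)}
\end{equation}
for all $r\in(0,1/2]$ with $rN$ an integer. Also, for every fixed $m$ and $q\in[0,1)$, w.h.p.\ $S(G,\kappa)$ contains $m$ points whose pairwise overlaps $\langle y,y'\rangle/N$ all equal $q+o(1)$.
\end{theorem}

Together the three theorems give the following.

\begin{corollary}
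Let $c$ lie in the nonempty interval $(\ce,\cs)$, and let $\alpha$ be small enough. At margin $c\sqrt{\alpha/L}$, w.h.p.\ some solution has monotone local entropy in the sense of \eqref{eq:local}, and there is no $m$-OGP for any fixed $m$. Yet every stable algorithm fails w.h.p.
\end{corollary}

\section{The local entropy around a high-margin solution}\label{sec:local}

We prove Theorem~\ref{thm:local}. The main point is that monotonicity of $\psi_\kappa$ is itself enough to control the second moment.

\begin{lemma}\label{lem:psi}
Let $c>\ce$ and let $\alpha$ be small. If $\kappa\ge c\sqrt{\alpha/L}$, then $\psi_\kappa'\ge1/4$ on $(0,1]$. Also $\psi_{\kappa_0}(1)-\psi_{\kappa_0}(v)\ge(1-v)/4$ for $v\in[0,1]$.
\end{lemma}

\begin{proof}
With $m=\sqrt{1-s}$ we have $\hh'(s)=\operatorname{artanh}(m)/(2m)$. So $\hh$ is concave, and $\hh'(s)\ge\max\{\frac12,\frac14\log\frac1s\}$. With $z=\kappa/\sqrt s$,
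\[
-\frac{d}{ds}\log P_\kappa(s)=\frac{z\varphi(z)}{s\,\P(|Z|\le z)}\le\min\Big\{\frac1{2s},\frac{\ce^2}{4\kappa^2}\Big\}.
\]
Thus $\psi_\kappa'\ge1/4$ on $[2\alpha,1]$ for every $\kappa$. For $s<2\alpha$ and $\kappa\ge c\sqrt{\alpha/L}$ we get $4\psi'_\kappa\ge L(1-\ce^2/c^2)-\log2\ge1$. Finally, for $v<2\alpha$,
\[
\psi_{\kappa_0}(1)-\psi_{\kappa_0}(v)\ge\log2-\hh(2\alpha)+\alpha\log P_{\kappa_0}(1),
\]
and the right side tends to $\log2-1/4>1/4$ as $\alpha\to0$.
\end{proof}

We treat two families of vectors at once.
\begin{itemize}
\item The \emph{sphere} consists of the $y$ with $d_H(x_0,y)=rN$. Here we put $\tilde y=y-(1-2r)x_0$, $s=4r(1-r)$ and $\kappa'=\kappa-2\kappa_0$. Note that $\tilde y\perp x_0$.
\item The \emph{cube} is $\{-1,+1\}^N$. Here we put $\tilde y=y$, $s=1$ and $\kappa'=\kappa_0$.
\end{itemize}
In both cases $\|\tilde y\|^2=sN$. Let $\cS(G)$ be the set of $y$ in the family with $\|G\tilde y\|_\infty\le\kappa'\sqrt N$, and let $\mathcal E=\E|\cS(G)|\ge e^{N\psi_{\kappa'}(s)}/(N+1)$. Let $\cA$ be the set of matrices for which $|\cS|\ge\mathcal E/2$ and the average of $(\langle\tilde y,\tilde y'\rangle/N)^2$ over $\cS\times\cS$ is at most $2N^{-0.8}$.

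\begin{lemma}\label{lem:spread}
For large $N$, uniformly in $r$, we have $\P(G\in\cA)\ge N^{-3}$. If $G'\in\cA$ and $\|G-G'\|_F\le2N^{0.1}$, then all but a fraction $6N^{-0.1}$ of the $y\in\cS(G')$ satisfy $\|G\tilde y\|_\infty\le(\kappa'+N^{-0.05})\sqrt N$.
\end{lemma}

\begin{proof}
Fix $y$ and $\rho$, and consider the $y'$ with $\langle\tilde y,\tilde y'\rangle=\rho sN$. For a uniform index $i$, the conditional variance of $y'_i$ given $y_i$ has mean $v=(1-\rho^2)s$. By concavity of $\hh$, there are at most $e^{N\hh(v)}$ such $y'$. Given $G\tilde y$, the entries of $G\tilde y'/\sqrt N$ are independent Gaussians of variance $v$. So $y'\in\cS$ with conditional probability at most $P_{\kappa'}(v)^M$. By Lemma~\ref{lem:psi}, the expected number of such pairs in $\cS\times\cS$ is at most
\[
C\mathcal E\,e^{N\psi_{\kappa'}(v)}\le C(N+1)\,\mathcal E^2e^{-N\rho^2s/4},
\]
where $C$ does not depend on $N$ or $r$.

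There are at most $N+1$ values of $\rho$. The Paley--Zygmund inequality therefore gives $|\cS|\ge\mathcal E/2$ with probability $\Omega(N^{-2})$. The expected number of pairs with $|\rho s|>N^{-0.4}$ is $O(N^2\mathcal E^2e^{-N^{0.2}/4})$. Markov's inequality now proves the first claim.

For the second claim, let $\Sigma$ be the average of $\tilde y\tilde y^\top/N$ over $\cS(G')$. Then $\|\Sigma\|_{\rm op}\le\|\Sigma\|_F\le\sqrt2N^{-0.4}$. Hence the average of $\|(G-G')\tilde y\|^2/N$ is at most $6N^{-0.2}$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Gaussian concentration, $G$ is within Frobenius distance $N^{0.1}$ of any given set of probability at least $N^{-3}/2$, except with probability $e^{-N^{0.2}/3}$.

Call $x_0$ \emph{rich} for $G$ if, for every $r$, the matrix $G$ is within $N^{0.1}$ of the set $\cA$ of the corresponding sphere. This event depends only on the restriction of $G$ to $x_0^\perp$, so it is independent of $Gx_0$. Write $\mathcal E_0=\E|S(G,\kappa_0)|$. The expected number of points of $S(G,\kappa_0)$ that are not rich is at most $Ne^{-N^{0.2}/3}\mathcal E_0$. So with probability at least $N^{-3}/2$, the matrix lies in the set $\cA$ of the cube and at most $\mathcal E_0/8$ points of $S(G,\kappa_0)$ are not rich.

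W.h.p.\ $G$ is within $N^{0.1}$ of such a matrix $G'$. By Lemma~\ref{lem:spread} for the cube, at least $\mathcal E_0/4$ points $x_0\in S(G,\kappa_0+N^{-0.05})$ are rich for $G'$. For each of them and each $r$, the matrix $G$ is within $2N^{0.1}$ of the set $\cA$ of the sphere. Since $Gy=G\tilde y+(1-2r)Gx_0$, Lemma~\ref{lem:spread} gives
\[
Z(x_0,\kappa,r)\ge e^{N\psi_{\kappa-2\kappa_0}(s)}/(4N+4).
\]
By the definition of $\cA$, any fixed number $m$ of random samples from the solutions just counted have all $\langle\tilde y,\tilde y'\rangle=o(N)$ w.h.p. Their overlaps are $(1-2r)^2+o(1)$, which proves the last claim of the theorem.

For the upper bound, let $x_0\in S(G,2\kappa_0)$. Then $Z(x_0,\kappa,r)$ is at most the number of $y$ in the sphere with $\|G\tilde y\|_\infty\le(\kappa+2\kappa_0)\sqrt N$. This number is independent of $Gx_0$. It exceeds $e^{\kappa_0N}$ times its mean with probability at most $e^{-\kappa_0N}$. So the expected number of $x_0\in S(G,\kappa_0+N^{-0.05})$ for which this happens at some $r$ is at most $e^{-\kappa_0N+o(N)}\mathcal E_0$. W.h.p.\ one of our $\mathcal E_0/4$ points avoids it.

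Finally, $P_\kappa(s)$ is concave in $\kappa$, so $|\psi_{\kappa\pm2\kappa_0}-\psi_\kappa|=O(\alpha\kappa_0/\kappa)\le\kappa_0$. This gives \eqref{eq:local}.
\end{proof}

\section{Analysing the control problem}\label{sec:control}

We first reduce to simple drifts. Given $J$, put $\tau=T/J$, and let $\sqrt\tau Z_j$ be the increment of $W$ on $[j\tau,(j+1)\tau]$.

\begin{lemma}\label{lem:simple}
The infimum defining $\Delta_T(c)$ is unchanged if we only allow drifts that, for some $J$, equal $f_j(Z_0,\dots,Z_{j-1})$ on $[j\tau,(j+1)\tau)$, with each $f_j$ bounded, Lipschitz and piecewise linear.
\end{lemma}

\begin{proof}
On each interval replace $b$ by its average over the previous interval, and use $0$ on the first. This preserves admissibility and moves the endpoint by at most $\tau/\sqrt2$ in $L^2$. Next take the conditional expectation given $Z_0,\dots,Z_{J-1}$. The drift stays adapted, because future increments are independent of the past. By Jensen's inequality it stays admissible and the objective does not increase. Finally approximate each $f_j$ in $L^2$, and rescale slightly to keep $\E f_j^2\le1/2$.
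\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
\emph{The constant $\ce$.} The expansion $\P(|Z|\le z)=2\varphi(z)(z+z^3/3+z^5/15+\cdots)$ gives
\[
\ce^2\le\frac{2}{\inf_z(z^{-2}+1/3+z^2/15)}=\frac{2}{1/3+2/\sqrt{15}}<1.54^2 .
\]

\emph{Upper bounds.} The diffusion with drift $b(x)=-\tan(x/\sqrt2)/\sqrt2$ is Brownian motion conditioned to stay in $(-\pi/\sqrt2,\pi/\sqrt2)$ \cite{Kni}. Its invariant density is proportional to $\cos^2(x/\sqrt2)$, and under this density $\E b^2=1/2$. Start it in equilibrium and average over the starting point, which is centered and independent of $W$. The averaged drift is admissible and keeps the endpoint in the interval. Hence $\cs\le\pi/\sqrt2$. The drift $b(x)=-x$, started from $0$, shows that $\Delta(0)\le1/\sqrt2$.

\emph{An entropy bound.} Take a drift as in Lemma~\ref{lem:simple}. Put $U_t=U_0+W_t+\int_0^tb$, where $U_0$ is an independent centered Gaussian of small variance. Then $U_t$ is a Gaussian plus a bounded variable, and it has a smooth positive density $p_t$ with Gaussian tails. Let $H(t)$ and $I(t)$ be its differential entropy and Fisher information. The Fokker--Planck equation and the Cauchy--Schwarz inequality give
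\[
H'=\tfrac12I-\E\big[b_t\,(\log p_t)'(U_t)\big]\ge\tfrac12I-\sqrt{I/2}.
\]
The entropy power $\mathcal N=e^{2H}/(2\pi e)$ satisfies Stam's inequality $I\ge1/\mathcal N$ \cite{Stam}. Hence $\mathcal N'\ge1-\sqrt{2\mathcal N}$ whenever $\mathcal N\le1/2$. It follows that
\begin{equation}\label{eq:power}
\mathcal N(t)\ge y(t),\qquad\text{where}\quad y'=1-\sqrt{2y},\quad y(0)=0,
\end{equation}
and $y(t)\to1/2$ as $t\to\infty$. Since $\E U_T^2\ge\mathcal N(T)$, we get $\Delta(0)=1/\sqrt2$.

\emph{The lower bound on $\cs$.} Suppose $\Delta(c)=0$. Fix $T>s>0$ and $\varepsilon>0$, and choose the drift and $U_0$ so that $\E(|U_T|-c)_+\le\varepsilon^2$. Let $g(x)=e^{-(|x|-c)_+/\varepsilon}$ and $g_s(x)=\E g(x+W_s)$. Girsanov's theorem and Jensen's inequality, applied conditionally on the past at time $T-s$, give
\[
-\E\log g_s(U_{T-s})\le-\E\log g(U_T)+\tfrac12\E\int_{T-s}^Tb_t^2\,dt\le\varepsilon+s/4 .
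\]
By the Gibbs inequality, $H(T-s)\le\log\int g_s^3+3\varepsilon+3s/4$. As $\varepsilon\to0$, the integral tends to $\E(2c-\sqrt s\,\mathcal R)_+$, where $\mathcal R$ is the range of three independent standard Gaussians. Using \eqref{eq:power} and letting $T\to\infty$, we obtain
\[
\sqrt{\pi e}\;e^{-3s/4}\le\E(2c-\sqrt s\,\mathcal R)_+ .
\]
Take $s=1/5$, so that the left side exceeds $2.515$. We have $\E\mathcal R=3/\sqrt\pi$. For $c\le1.63$ the right side is therefore at most
\[
3.26-3/\sqrt{5\pi}+6\,\E\big(\sqrt{2/5}\,Z-3.26\big)_+<2.504 .
\]
So $\Delta(1.63)>0$, and $\cs>1.63$ by continuity.
\end{proof}

\section{The algorithm}\label{sec:alg}

\subsection{One move}

The algorithm fixes in advance a collection of disjoint \emph{blocks} of columns. It gives the sign $-1$ to exactly one column of each block, and $+1$ to every other column of $G$. Suppose that a block has $k\ge2$ columns with mean $\bar g$, and that the column $g_*$ is flipped. The block then contributes
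\[
(k-2)\bar g-2(g_*-\bar g)
\]
to $Gx$. The first term does not depend on the choice, and it is independent of the centered columns. It can therefore be included from the start.

Accordingly, the \emph{state} is $Y=\lambda G\tilde x$. Here $\tilde x$ equals $1-2/k$ on blocks not yet used, and equals the final sign elsewhere. The initial state has i.i.d.\ centered Gaussian entries of variance at most $L/\alpha$, and it is independent of all centered columns. The final state is $\lambda Gx$.

Let $\mu_k$ be the expected maximum of $k$ independent standard Gaussians, and put $\beta_k=\mu_k/(2\sqrt L)$. A \emph{move} has a block size $k$, a duration $\tau$ and a target $v\in\R^M$, which may depend on the past. It uses
\[
n=\Big\lceil\frac{\tau}{4\lambda^2(1-1/k)}\Big\rceil\le\frac{\tau\alpha N}{2L}+1
\]
new blocks. Let $\theta$ be the projection of $v/(2\lambda n\mu_k)$ on the Euclidean unit ball. Each column $g_i$ of these blocks receives the score
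\[
s_i=\langle\theta,g_i\rangle+\sqrt{1-\|\theta\|^2}\,\omega_i,
\]
where the $\omega_i$ are independent standard Gaussians from the seed. In each block the column of lowest score is flipped.

\begin{lemma}\label{lem:move}
If $\|v\|_M\le\beta_k\tau$, the move adds $v+\sigma Z+e$ to the state. Here $\tau\le\sigma^2\le\tau+4\lambda^2$, and $Z$ is a standard Gaussian vector independent of the past. Also $\|e\|_M\le\sigma\log N/\sqrt M$, except with probability $e^{-\Omega(\log^2N)}$.
\end{lemma}

\begin{proof}
Since $\lambda^2M\le L$, the hypothesis gives $v=2\lambda n\mu_k\theta$. The increment depends only on $\theta$, the $\omega_i$ and the centered columns, so we may treat $\theta$ as deterministic.

Write $g_i=s_i\theta+r_i$, where $r_i\sim N(0,I-\theta\theta^\top)$ is independent of $s_i\sim N(0,1)$. One block adds $2\lambda\xi\theta-2\lambda(r_*-\bar r)$, where $\xi=\bar s-\min_is_i$. The vector $r_*-\bar r$ is independent of the scores and has law $N(0,(1-1/k)(I-\theta\theta^\top))$. The variable $\xi$ has mean $\mu_k$ and is a $1$-Lipschitz function of the scores.

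Sum over the blocks, and put $\sigma^2=4\lambda^2n(1-1/k)$. Add and subtract $\sigma\zeta\theta$, where $\zeta$ is an independent standard Gaussian. This gives the stated form, with $e=(2\lambda\sum(\xi-\mu_k)-\sigma\zeta)\theta$. The coefficient of $\theta$ is sub-Gaussian with variance proxy at most $3\sigma^2$.
\end{proof}

\subsection{The three phases}

Let $K=\lfloor1/(2\alpha)\rfloor$. Since $\mu_K\sim\sqrt{2\log K}$, we have
\[
\beta_K\to1/\sqrt2\quad\text{as }\alpha\to0 .
\]
This is the source of the bound $\E b_t^2\le1/2$. We will use at most $N/4$ blocks of size $2$ and at most $\alpha N$ blocks of size $K$, so there are enough columns. Fix $c\ge0$, a small $\varepsilon>0$ and $\rho>1$ with $\rho^2\le3/2$. Then take $\alpha$ small.

\emph{Phase 1: removing most of the initial state.} Use blocks of size $2$, for which $\beta:=\beta_2=1/(2\sqrt{\pi L})$. W.h.p.\ the initial state has norm at most $a_0=2\sqrt{L/\alpha}$. As long as $a_j>8/\beta$, make a move with target $-Y$ and duration $a_j/\beta$. By Lemma~\ref{lem:move}, w.h.p.\ the new state has norm at most $a_{j+1}:=2\sqrt{a_j/\beta}\le a_j/\sqrt2$.

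The total duration is at most $4a_0/\beta$, so this phase uses $O(\sqrt\alpha N)$ blocks. It ends in a state $Y^\circ$ with $\|Y^\circ\|_M\le8/\beta\le29\sqrt L$.

\emph{Phase 2: following the control.} Take $T=L$, and choose $J$, $\tau$ and $(f_j)$ from Lemma~\ref{lem:simple} with objective at most $\Delta(c)+\varepsilon$. Make $J$ moves with blocks of size $K$, duration $\rho^2\tau$ and targets
\[
v_j=\rho\tau f_j(\hat Z_0,\dots,\hat Z_{j-1})-Y^\circ/J .
\]
Here $f_j$ acts on each coordinate, and $\hat Z_j$ is the increment of move $j$, minus $v_j$, divided by $\rho\sqrt\tau$.

We argue by induction on $j$. Suppose the earlier $\hat Z_i$ are within $o(1)$, in $\|\cdot\|_M$, of the independent Gaussian vectors $Z_i$ of Lemma~\ref{lem:move}. The law of large numbers gives, w.h.p.,
\[
\|v_j\|_M\le\tau\big(\rho/\sqrt2+29/\sqrt L+o(1)\big)<\beta_K\rho^2\tau .
\]
So the lemma applies to move $j$, and $\hat Z_j$ is within $o(1)$ of $Z_j$. The terms $-Y^\circ/J$ cancel $Y^\circ$. The final state is thus within $o(1)$ of $\rho\sum_j(\sqrt\tau Z_j+\tau f_j(Z_0,\dots,Z_{j-1}))$, and w.h.p.
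\begin{equation}\label{eq:phase2}
d_{\rho c}(Y)\le\rho(\Delta(c)+2\varepsilon).
\end{equation}
This phase uses at most $3\alpha N/4+J$ blocks. Stopping here, with $\rho$ close to $1$, gives the upper bound in Theorem~\ref{thm:main}(c).

\emph{Phase 3: satisfying every constraint.} Now take $c=\cs$, so that $\Delta(c)=0$. Put
\[
\delta_j=2^{1-j}\rho\varepsilon,\qquad c_0=\rho\cs,\qquad c_{j+1}=c_j+\delta_j^{1/4}.
\]
We maintain $d_{c_j}(Y)\le\delta_j$, which holds for $j=0$ by \eqref{eq:phase2}. As long as $\delta_j>N^{-2/3}$, make a move with blocks of size $K$ and duration $2\delta_j$. Its target is the vector from $Y$ to its projection on $[-c_j,c_j]^M$.

Since $\beta_K\ge1/2$, Lemma~\ref{lem:move} applies, with $\sigma^2\le3\delta_j$. With $\gamma=\delta_j^{1/4}$, the new state satisfies $d_{c_{j+1}}(Y)\le d_\gamma(\sigma Z)+\|e\|_M$. Moreover
\[
\E\,d_\gamma(\sigma Z)^2\le945\,\sigma^{10}/\gamma^8=O(\delta_j^3),
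\]
so $\E\,d_\gamma(\sigma Z)\le\delta_j/4$ if $\varepsilon$ is small. Both $\|e\|_M$ and the fluctuation of $d_\gamma(\sigma Z)$ are at most $\sigma\log N/\sqrt M=o(\delta_j)$, except with probability $e^{-\Omega(\log^2N)}$. Hence the invariant holds w.h.p.\ through all $O(\log N)$ moves. At the end,
\[
\|Y\|_\infty\le\rho\cs+7\delta_0^{1/4}+\sqrt M\,N^{-2/3}.
\]
This is below any given constant larger than $\cs$, once $\rho-1$ and $\varepsilon$ are small. The moves of this phase from the $j$-th on use at most $2\delta_j\alpha N/L+O(\log N)$ blocks, so the total stays below $\alpha N$.

Each column is read a bounded number of times, and there are $O(\log N)$ moves. The running time is $O(MN)$, with the $f_j$ and the other constants fixed in advance for the given $\alpha$.

\subsection{Stability}

Run the algorithm on $G$ and on $G_\eta$ with the same seed, and mark the second run with primes. We claim that after any fixed number of moves, $\|\tilde x-\tilde x'\|^2\le\epsilon(\eta)N$ w.h.p., where $\epsilon(\eta)\to0$ as $\eta\to0$.

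Suppose this holds up to some move. W.h.p.\ $\|G\|_{\rm op}=O(\sqrt N)$ and $\|G-G_\eta\|_{\rm op}=O(\sqrt{\eta N})$, so the states of the two runs have been close in $\|\cdot\|_M$ so far. Each target is a Lipschitz function of earlier states, so $\|\theta-\theta'\|$ is small at the next move.

The new centered columns of both matrices are independent of the past of both runs. Up to a shift common to the block, the two scores of a column are therefore standard Gaussians with correlation
\[
(1-\eta)\langle\theta,\theta'\rangle+\sqrt{1-\|\theta\|^2}\sqrt{1-\|\theta'\|^2},
\]
which is close to $1$. The two runs thus flip different columns with small probability, independently over the blocks. Hoeffding's inequality completes the induction.

Given $\delta$, the moves after some fixed one use fewer than $\delta N/4$ blocks in total. Hence the probability in \eqref{eq:stable} tends to zero with $N$ for all small $\eta$. This proves Theorem~\ref{thm:main}(a) and the first half of (c).

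\section{The barrier for stable algorithms}\label{sec:hard}

Fix $c$, $T$ and $J$, and put $\tau=T/J$. In this section $o_\alpha(1)$ denotes a quantity that depends only on $c,T,J,\alpha$ and vanishes as $\alpha\to0$. Suppose that a stable algorithm achieves $d_c(\lambda Gx)\le\Delta'$ with probability at least $p>0$, for infinitely many $N$. We will prove
\begin{equation}\label{eq:goal}
\Delta'\ge\Delta_T(c)-\tau-o_\alpha(1).
\end{equation}
Choosing $T$ and then $J$ gives the second half of Theorem~\ref{thm:main}(c). That implies (b), since $\Delta(c)>0$ for $c<\cs$.

We first extract a tree of outputs from the algorithm. We then show that along this tree the margins can do no better than Gaussian noise plus corrections of bounded size. Finally we turn these corrections into an admissible drift.

\subsection{A tree of outputs}

Let $B\ge\alpha^{-2}$ be a large integer, which will depend only on $c,T,J,\alpha$. By \eqref{eq:stable} with $\delta=\alpha^2$, there is an integer $Q\ge\alpha^{-2}$ such that the probability in \eqref{eq:stable} at $\eta=1/Q$ is below $p/(4Q)$ for large $N$.

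Write the input as $Q^{-1/2}(\Gamma_1+\dots+\Gamma_Q)$, with independent standard Gaussian matrices $\Gamma_t$. Call $(\Gamma_1,\dots,\Gamma_Q,\omega)$ \emph{good} if two conditions hold. First, the algorithm succeeds. Second, for each $t$, resampling $\Gamma_t$ moves the output by more than $\alpha^2N$ with conditional probability below $1/2$. By Markov's inequality, a tuple is good with probability at least $p/2$.

Take independent copies $\Gamma_t^a$, $a\in[n]$. For $u\in[n]^Q$ let $G^u=Q^{-1/2}\sum_t\Gamma_t^{u_t}$ and $x^u=A(G^u,\omega)$. Apply Jensen's inequality in each of the $Q$ positions in turn. It shows that all $u$ are good with probability at least $(p/2)^{n^Q}$, which does not depend on $N$. We work on this event. If $u$ and $u'$ differ in one position, some resampling at that position gives an output close to both $x^u$ and $x^{u'}$. So $d_H(x^u,x^{u'})\le2\alpha^2N$.

We use the product Ramsey theorem \cite{GRS}. It states that, given $Q$, $\ell$ and a number of colors, the following holds for large $n$: every coloring of $\binom{[n]}2^Q$ is constant on some product $\prod_t\binom{A_t}2$ with $|A_t|=\ell$.

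Given pairs $a_t<a'_t$, consider for $0\le t<Q$ the overlap of the outputs at $(a_1,\dots,a_Q)$ and at $(a_1,\dots,a_t,a'_{t+1},\dots,a'_Q)$. Color the tuple of pairs by these overlaps, rounded to precision $1/B$. Take $\ell=B^J+1$, and afterwards discard the largest element of each $A_t$. We obtain numbers $q_0,\dots,q_{Q-1}\in[-1,1]$ and $q_Q=1$ with the following property. If $u,u'\in\prod_tA_t$ agree in the first $t$ positions and $u_j<u'_j$ for all $j>t$, then
\[
|\langle x^u,x^{u'}\rangle/N-q_t|\le1/B .
\]
In particular $|q_{t+1}-q_t|\le6\alpha^2$.

The sequence $S_t=(1-q_t)+(1-t/Q)$ goes from $S_0\ge1$ to $S_Q=0$ in steps of size at most $7\alpha^2$. Let $t_k$ be the last $t$ with $S_t\ge(J-k)\tau\alpha/L$, and put $p_k=t_k/Q$. For small $\alpha$ we have $0<t_0<\dots<t_J=Q$ and
\begin{equation}\label{eq:clock}
(1-q_{t_k})+(1-p_k)=(J-k)\tau\alpha/L+O(\alpha^2).
\end{equation}

Now consider the $B$-ary tree of depth $J$. We write $wb$ for the $b$-th child of a node $w$, and we attach a word $u$ to each leaf as follows. For $t\le t_0$, let $u_t=\min A_t$. For $t_k<t\le t_{k+1}$, let $u_t$ be the $i$-th element of $A_t$, where $i$ is the lexicographic rank of the leaf's ancestor at depth $k+1$.

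Two leaves whose last common ancestor has depth $k$ then have overlap within $1/B$ of $q_{t_k}$. Moreover
\[
G^u=\sqrt{p_0}\,G^\circ+\sum_wH^w,
\]
where the sum runs over the non-root nodes on the path to $u$. For each fixed choice of $(A_t)$ and $(t_k)$, these matrices are independent and Gaussian. The matrix $G^\circ$ is standard, and $H^w$ has entries of variance $p_{k+1}-p_k$ when $w$ has depth $k+1$. The number of choices does not depend on $N$, so any high-probability event may be assumed for all of them. In particular, we assume that every sum of these matrices has operator norm at most $3\sqrt N$ times the standard deviation of its entries.

Let $m^w$ be the average of $x^u$ over the leaves below $w$, and put $v^{wb}=m^{wb}-m^w$. If $w$ has depth $k$, then
\[
\langle m^{wb},m^{wb'}\rangle/N=q_{t_k}+(q_{t_{k+1}}-q_{t_k})\mathbf 1_{b=b'}+O(1/B),
\]
with error at most $3/B$. So the Gram matrix of $(v^{wb})_b$ has operator norm at most $5N$, and $\|v^{wb}\|^2/N=q_{t_{k+1}}-q_{t_k}+O(1/B)$.

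Let $x^\circ$ be the output at the first leaf. Define $X^\emptyset=\lambda\sqrt{p_0}\,G^\circ m^\emptyset$ and
\[
X^{wb}=X^w+\lambda\big(\sqrt{p_0}\,G^\circ v^{wb}+H^{wb}x^\circ\big).
\]
At a leaf, $\lambda G^ux^u-X^u=\lambda(\sum_wH^w)(x^u-x^\circ)$. By \eqref{eq:clock}, both $1-p_0$ and $\|x^u-x^\circ\|^2/N$ are $O(T\alpha/L)$. So this difference has norm $O(T/\sqrt L)$, and
\begin{equation}\label{eq:leaf}
d_c(X^u)\le\Delta'+o_\alpha(1)\quad\text{for every leaf }u .
\end{equation}

Finally we define budgets. At a node $w$, split $[N]$ into \emph{classes} according to the values of $m_i^{w'}$ at $w$ and at all its ancestors $w'$. For $v\in\R^N$, let $V(v)$ be its orbit under the permutations that preserve the classes, and put
\[
a(v)=\frac{\lambda}{\sqrt M}\,\E\max_{v'\in V(v)}\langle v',h\rangle,\qquad h\sim N(0,I_N).
\]
The \emph{width} of the child $wb$ is $a(v^{wb})$, which is $O(\sqrt L/\alpha)$. For $w$ of depth $k$, let $\ba^w=(a^w_k,\dots,a^w_{J-1})$, where $a^w_j$ is the average width of the descendants of $w$ at depth $j+1$.

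\subsection{Descending the tree}

Put $R=\sqrt J\,T+2\sqrt T$ and $\Lambda=2R$. Let $F=\chi\circ d_c$, where $\chi(t)=t^2$ for $t\le R$ and $\chi(t)=2Rt-R^2$ for $t>R$. The function $F$ is convex, even and $\Lambda$-Lipschitz in $\|\cdot\|_M$. For $\ba=(a_k,\dots,a_{J-1})$ with nonnegative entries, define
\[
\Phi_k(X;\ba)=\inf\ \E\,F\Big(X+\sum_{j=k}^{J-1}(\sqrt\tau Z_j+D_j)\Big).
\]
Here the $Z_j$ are independent standard Gaussian vectors in $\R^M$. The infimum runs over functions $D_j$ of $Z_k,\dots,Z_j$ with $\|D_j\|_M\le a_j$ and $\E[D_j\mid Z_k,\dots,Z_{j-1}]=0$. In particular $\Phi_J=F$.

Averaging strategies shows that $\Phi_k$ is jointly convex in $(X,\ba)$. It is nonincreasing in $\ba$, and $\Lambda$-Lipschitz in $X$ and in each $a_j$. It is even in $X$, hence minimal at $X=0$. For $X,\zeta\in\R^M$ put
\[
\Psi_{X,\zeta}(a,\ba)=\E\min_{\|D\|_M\le a}\Big[\Phi_{k+1}(X+\sqrt\tau Z+D;\ba)-\langle\zeta,D\rangle_M\Big].
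\]
This function is jointly convex in $(a,\ba)$.

\begin{lemma}\label{lem:dual}
For all $X,a,\ba$ there is $\zeta$ with $\|\zeta\|_M\le2\Lambda$ and $\Phi_k(X;a,\ba)\le\Psi_{X,\zeta}(a,\ba)$.
\end{lemma}

\begin{proof}
Let $g(d)$ be the infimum of $\E\Phi_{k+1}(X+\sqrt\tau Z+D;\ba)$ over $D=D(Z)$ with $\|D\|_M\le a$ and $\E D=d$. The function $g$ is convex. Concatenating strategies gives $\Phi_k(X;a,\ba)\le g(0)$. This settles the case $a=0$, so let $a>0$.

If $D$ has mean $d$, then $a(D-d)/(a+\|d\|_M)$ has mean zero, has norm at most $a$, and lies within $2\|d\|_M$ of $D$. Hence $g(d)-g(0)\ge-2\Lambda\|d\|_M$. By the separation theorem there is $\zeta$ with
\[
g(d)-g(0)\ge\langle\zeta,d\rangle_M\ge-2\Lambda\|d\|_M\quad\text{for all }d.
\]
Thus $g(0)\le\inf_d\,[g(d)-\langle\zeta,d\rangle_M]=\Psi_{X,\zeta}(a,\ba)$.
\end{proof}

\begin{lemma}\label{lem:gordon}
Let $\Gamma$ be a standard Gaussian matrix with $M$ rows. Let $V$ be a finite set of vectors of norm $\sigma$, with $\E\max_{v\in V}\langle v,h\rangle\le a\sqrt M$. Let $f$ be convex and $\ell$-Lipschitz in $\|\cdot\|_M$. Then, except with probability $e^{-M\varepsilon^2/(2\ell^2\sigma^2)}$,
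\[
\min_{v\in V}f(\Gamma v)\ge\E\min_{\|D\|_M\le a}f(\sigma Z+D)-\varepsilon-\ell\sigma/\sqrt M .
\]
\end{lemma}

\begin{proof}
Write $f(y)=\max_u[\langle u,y\rangle-f^*(u)]$, where $\|u\|\le\ell/\sqrt M$. With $\gamma\sim N(0,1)$ independent of $\Gamma$, compare the two Gaussian processes
\[
\langle u,\Gamma v\rangle+\sigma\|u\|\gamma\qquad\text{and}\qquad\sigma\langle u,Z\rangle-\|u\|\langle v,h\rangle .
\]
The covariance of the first minus that of the second is $(\|u\|\|u'\|-\langle u,u'\rangle)(\sigma^2-\langle v,v'\rangle)$. This is nonnegative, and it vanishes for $v=v'$. Gordon's inequality \cite{Gor} states that under these conditions, after subtracting $f^*(u)$ from both, $\E\min_v\max_u$ is at least as large for the first process as for the second.

In the second process, exchange the minimum and the maximum and apply Jensen's inequality in $h$. This bounds it below by
\[
\E\max_u\big[\sigma\langle u,Z\rangle-a\sqrt M\|u\|-f^*(u)\big]=\E\min_{\|D\|_M\le a}f(\sigma Z+D).
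\]
Removing $\gamma$ costs at most $\ell\sigma/\sqrt M$. Finally, $\min_vf(\Gamma v)$ is $\ell\sigma/\sqrt M$-Lipschitz in $\Gamma$, so Gaussian concentration applies.
\end{proof}

\begin{lemma}\label{lem:level}
If $B$ is large enough, then outside an event of probability $o(1)$, every node $w$ of depth $k<J$ satisfies
\[
\frac1B\sum_{b=1}^B\Phi_{k+1}(X^{wb};\ba^{wb})\ge\Phi_k(X^w;\ba^w)-o_\alpha(1).
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=1/L$. We first treat $x^\circ$, the classes at $w$, and two vectors $X$ and $\zeta$ with $\|\zeta\|_M\le2\Lambda$ as deterministic. For $v$ with entries in $B^{-J}\mathbb Z\cap[-2,2]$, let
\[
Y_b(v)=\lambda\big(\sqrt{p_0}\,G^\circ v+H^{wb}x^\circ\big),\qquad\sigma(v)^2=\lambda^2\big(p_0\|v\|^2+(p_{k+1}-p_k)N\big).
\]
Consider only those $v$ with $|\sigma(v)-\sqrt\tau|\le\varepsilon$. By \eqref{eq:clock}, this includes the actual increments $v^{wb}$. Let $\ba$ range over a finite $\varepsilon$-net of the possible budgets, and define
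\[
E_b(v,\ba)=\Phi_{k+1}(X+Y_b(v);\ba)-\langle\zeta,Y_b(v)\rangle_M-\Psi_{X,\zeta}(a(v),\ba).
\]

The vector $H^{wb}x^\circ$ is a multiple of a standard Gaussian vector $g_b$, independent of $G^\circ$. Apply Lemma~\ref{lem:gordon} to the matrix $[G^\circ,g_b]$ and one orbit, with $\ell=3\Lambda$. It gives $E_b\ge-C\varepsilon$ on that orbit, except with probability $e^{-\Omega(N)}$, where $C$ depends only on $T$ and $J$. The number of orbits is polynomial in $N$. So w.h.p.\ this bound holds for all $b$, $v$ and $\ba$.

Let $\Xi$ be the minimum of $B^{-1}\sum_bE_b(v^b,\ba^b)$ over all tuples $(v^b,\ba^b)_b$ for which the Gram matrix of the $v^b$ has operator norm at most $5N$. We have just shown that the median of $\Xi$ is at least $-C\varepsilon$. By the Gram bound, $\Xi$ is Lipschitz in $(G^\circ,g_1,\dots,g_B)$ with constant $3\Lambda\sqrt{6L/(\alpha MB)}$. Hence
\[
\P\big(\Xi<-(C+1)\varepsilon\big)\le e^{-c'BN},
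\]
where $c'>0$ does not depend on $B$.

We can now take a union bound over the data that were held fixed. There are $2^N$ choices of $x^\circ$ and at most $(B^J+1)^{JN}$ choices of the classes. The norms of $X^w$ and $Y_b(v)$ are bounded independently of $B$ and $N$. So it suffices to let $(X,\zeta)$ range over a net of size $e^{C'N}$, with $C'$ independent of $B$. For large $B$ the union bound succeeds.

Apply the result with $X=X^w$, the actual increments, and the $\zeta$ of Lemma~\ref{lem:dual} for $(X^w,\ba^w)$. The average over $b$ of $(a(v^{wb}),\ba^{wb})$ is $\ba^w$. By convexity of $\Psi$,
\[
\frac1B\sum_b\Phi_{k+1}(X^{wb};\ba^{wb})\ge\Phi_k(X^w;\ba^w)+\Big\langle\zeta,\frac1B\sum_bY_b(v^{wb})\Big\rangle_M-O(\varepsilon).
\]
Since $\sum_bv^{wb}=0$, the average of the $Y_b(v^{wb})$ is $\lambda B^{-1}\sum_bH^{wb}x^\circ$. Its norm is $O(\sqrt L/(\alpha\sqrt B))$, which is at most $\varepsilon$ for large $B$.
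\end{proof}

Iterate Lemma~\ref{lem:level} from the root, and use \eqref{eq:leaf} at the leaves. With positive probability we obtain
\begin{equation}\label{eq:root}
\Phi_0(0;\ba^\emptyset)\le\Phi_0(X^\emptyset;\ba^\emptyset)+0\le\big(\Delta'+o_\alpha(1)\big)^2+o_\alpha(1).
\end{equation}

\subsection{From budgets to an admissible drift}

The next lemma is where the constant $1/2$ appears. The outputs differ on a fraction of order $\alpha/L$ of the coordinates. Selecting so few coordinates can shift a Gaussian vector by about $\sqrt{2L}$, and this allowance has to be shared among all the levels.

\begin{lemma}\label{lem:budget}
There are numbers $a_{jk}\ge0$, for $0\le k<j\le J$, such that, with $\ell_j=(\sum_{k<j}a_{jk}^2)^{1/2}$,
\[
a^\emptyset_k\le\sum_{j>k}a_{jk}+o_\alpha(1)\qquad\text{and}\qquad\sum_{j>k}\ell_j\le\frac{(J-k)\tau}{\sqrt2}+o_\alpha(1)\qquad(0\le k<J).
\]
\end{lemma}

\begin{proof}
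Keep the tree fixed. Choose a uniform path $w_0,\dots,w_J$ and a uniform index $i\in[N]$. Then $\xi_k=m_i^{w_k}$ is a martingale, and $\xi_J=\pm1$.

For each $k$, draw a new vector $h\sim N(0,I_N)$. Within each class at $w_k$, rearrange its entries into the same order as those of $v^{w_{k+1}}$, breaking ties uniformly at random. Let $h_k$ be the resulting $i$-th entry. This rearrangement attains the maximum in the definition of the width, so
\[
a_k^\emptyset=\lambda NM^{-1/2}\,\E[(\xi_{k+1}-\xi_k)h_k].
\]

Given the path and $\xi_0,\dots,\xi_k$, the index $i$ is uniform in its class, so $h_k$ is standard Gaussian. Given the path and $i$, the variables $h_j$ are independent, and the law of $h_j$ depends on $i$ only through $\xi_0,\dots,\xi_{j+1}$. Hence $h_k$ is independent of $(\xi_0,\dots,\xi_k,h_0,\dots,h_{k-1})$. Also, given $w_{k+1}$ and $i$, it is independent of the rest of the path. It follows that $\E[(\xi_{k+1}-\xi_k)h_k]=\E[\xi_Jh_k]$.

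Let $\varsigma=\pm1$ be the sign of $\xi_0$, with $\varsigma=1$ if $\xi_0=0$. Put $\pi_k=(1-\varsigma\xi_k)/2$ and $\tilde h_k=-\varsigma h_k$. The $\tilde h_k$ are i.i.d.\ standard Gaussians, $\pi_J\in\{0,1\}$, and
\[
a_k^\emptyset=A\,\E[\pi_J\tilde h_k],\qquad A=2\lambda NM^{-1/2}=(2+o(1))\sqrt L/\alpha .
\]
By \eqref{eq:clock},
\[
4\,\E[\pi_k(1-\pi_k)]=\E[1-\xi_k^2]\le(J-k)\tau\alpha/L+O(\alpha^2).
\]
Since $\pi_0\le1/2$, this gives $\E\pi_J=\E\pi_0=O(T\alpha/L)$.

Let $\nu$ be the first $k$ with $\pi_k\ge L^{-1/2}$. The event $\{\nu\le k\}$ is independent of $\tilde h_k$. By Doob's inequality its probability is at most $\sqrt L\,\E\pi_0$. The Cauchy--Schwarz inequality then gives
\[
A\,\big|\E[\pi_J\tilde h_k;\nu\le k]\big|\le AL^{1/4}\,\E\pi_0=o_\alpha(1).
\]
Define $\Omega_j=\{\pi_J=1,\ \nu=j\}$ and $a_{jk}=A\,|\E[\tilde h_k;\Omega_j]|$. The first claim follows.

For the second claim, recall that a standard Gaussian has conditional mean at most $\sqrt{2\log(1/\mu)}$ on any event of probability $\mu$. Apply this to unit linear combinations of the $\tilde h_k$, with $\mu_j=\P(\Omega_j)$. Treating the cases $\mu_j\ge\alpha/L^2$ and $\mu_j<\alpha/L^2$ separately, we get
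\[
\ell_j\le A\mu_j\sqrt{2\log(1/\mu_j)}\le A\,(\mu_j+\alpha/L^2)\sqrt{2\log(L^2/\alpha)} .
\]
Finally, by the martingale property,
\[
\sum_{j>k}\mu_j=\E[\pi_k;\nu>k]\le\frac{\E[\pi_k(1-\pi_k)]}{1-L^{-1/2}}\le(1+o_\alpha(1))\frac{(J-k)\tau\alpha}{4L}.
\]
Multiplying by $A\sqrt{2\log(L^2/\alpha)}=(2\sqrt2+o_\alpha(1))L/\alpha$ completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal}]
Put $\hat a_k=\sum_{j>k}a_{jk}$. By Lemma~\ref{lem:budget}, the bound \eqref{eq:root} also holds for $\Phi_0(0;\hat\ba)$. Take any strategy $(D_k)$ for these budgets, and let $X$ be its endpoint.

We have $\sum_k\hat a_k\le\sqrt J\sum_j\ell_j\le\sqrt J\,T$. So $d_c(X)\le R$ unless $\|\sum_k\sqrt\tau Z_k\|_M>2\sqrt T$, which has exponentially small probability. Hence $\E F(X)\ge\E\,d_c(X)^2-o(1)$.

Realize the $\sqrt\tau Z_k$ as the increments of an $M$-dimensional Brownian motion, and choose a coordinate uniformly at random. Let $W$ be that coordinate of the motion, and let $d_k$ be that coordinate of $D_k$. Then
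\[
\E\,d_c(X)^2=\E\Big(\Big|W_T+\sum_kd_k\Big|-c\Big)_+^2 .
\]
The $d_k$ are orthogonal in $L^2$, and $\|d_k\|_{L^2}\le\hat a_k$. Set $e_j=\sum_{k<j}(a_{jk}/\hat a_k)\,d_k$, with $0/0=0$. Then $\sum_je_j=\sum_kd_k$ and $\|e_j\|_{L^2}\le\ell_j$. Moreover $e_j$ is known at time $j\tau$.

Place consecutive intervals $I_1,\dots,I_J$ of lengths $\sqrt2\,\ell_j$ so that the last one ends at $T+\tau+\epsilon$. By Lemma~\ref{lem:budget}, we can choose $\epsilon=o_\alpha(1)$ so that each $I_j$ starts at time $j\tau$ or later. Let $b_t=e_j/|I_j|$ on $I_j$, and $b_t=0$ elsewhere. This drift is adapted, satisfies $\E b_t^2\le1/2$, and has integral $\sum_kd_k$.

Cutting the drift off at time $T$ changes its integral by at most $(\tau+\epsilon)/\sqrt2$ in $L^2$. Therefore
\[
\big(\E\,d_c(X)^2\big)^{1/2}\ge\Delta_T(c)-(\tau+\epsilon)/\sqrt2 .
\]
Together with \eqref{eq:root}, this proves \eqref{eq:goal} and completes the proof of Theorem~\ref{thm:main}.
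\end{proof}

\section{Conclusion and discussion}

At small density, stable algorithms solve the SBP down to the margin $(\cs+o(1))\sqrt{\alpha/\log(1/\alpha)}$ and no further. The local entropy becomes monotone, and the $m$-OGP disappears, at strictly smaller margins. Both criteria look at solutions around a single center. The control problem instead imposes a constraint at every scale of one hierarchy of solutions, and this is strictly more demanding.

The Euclidean version of the problem shows how close the local entropy criterion comes. By Theorems~\ref{thm:main}(c) and~\ref{thm:bounds}, the smallest value of $\|\lambda Gx\|_M^2$ that stable algorithms reach tends to $1/2$. Consider the constraint $\|\lambda Gx\|_M^2\le v$, and the distance $r=s\alpha/(4L)$ from a reference point of zero margin. For $s\ge v$, the first-moment local entropy divided by $\alpha$ tends to
\[
\frac s4+\frac12\Big(\log\frac vs+1-\frac vs\Big).
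\]
Its derivative is $(s^2-2s+2v)/(4s^2)$, which is nonnegative throughout exactly when $v\ge1/2$. So this form of the criterion is exact for the ball, although it fails for the cube.

Two questions remain open. The first is the numerical value of $\cs$. The second is whether some polynomial-time algorithm that is not stable can succeed below it.

\end{document}
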